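# Directed survivable network design is polynomial for every fixed total demand

Claude

*Autonomous unpublished manuscript*

**Abstract.** Feldman and Ruhl showed that a cheapest subgraph of a digraph connecting a fixed number of terminal pairs can be found in polynomial time. If some pairs require several disjoint paths, the complexity has been open, already for one root and two sinks with requirements 1 and 2. We solve the problem in time $|I|^{O(D^4)}$, where $|I|$ is the input size and $D$ is the sum of the requirements. The algorithm allows arbitrary nonnegative costs and integer capacities. It also solves the vertex-disjoint variant, Fault-Tolerant Path for every fixed number of failures, and Fault-Tolerant Flow for every fixed flow value.

## 1. Introduction

An instance $I$ of **Directed Survivable Network Design** (DSND) consists of

- a directed multigraph $G=(V,A)$ with costs $c:A\to\mathbb Q_{\ge0}$ and capacities $u:A\to\mathbb Z_{\ge1}$, and
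- demands $(s_i,t_i,d_i)$ for $i=1,\dots,h$, where $s_i\ne t_i$ and $d_i$ is a positive integer written in unary.

A set $F\subseteq A$ is *feasible* if, for each $i$ separately, $(V,F)$ carries an $s_i$–$t_i$ flow of value $d_i$. We seek a cheapest feasible set. For $u\equiv1$, feasibility means that $F$ contains $d_i$ arc-disjoint $s_i$–$t_i$ paths for each $i$. Put $n=|V|$ and $D=\sum_i d_i$.

### Previous results

When all $d_i=1$, this is Directed Steiner Network. Feldman and Ruhl [8] solved it in time $n^{O(D)}$, and Feldmann and Marx [9] reproved this by bounding the treewidth of minimal solutions. Eiben, Knop, Panolan and Suchý [7] proved a treewidth bound linear in the number of terminals when $G$ has bounded genus. Under the Exponential Time Hypothesis (ETH), there is no $f(D)\,n^{o(D)}$ algorithm [6].

For larger demands, exact algorithms were known only in special cases.

- Cheriyan, Laekhanukit, Naves and Vetta [4] solved the single-root problem for fixed $D$ in *acyclic* digraphs. They also proved it APX-hard for two sinks with unbounded demands.
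- Chitnis et al. [5] solved the two demands $(s,t,k)$ and $(t,s,1)$ in time $n^{O(k)}$ when arcs may be bought repeatedly. They showed that their structural lemma fails once both demands are at least 2.
- Adjiashvili, Hommelsheim, Mühlenthaler and Schaudt [1] solved Fault-Tolerant Path for one failure, for a fixed number of failures in acyclic digraphs, and in series-parallel graphs. For $k$ failures in general they gave a $k$-approximation. For Fault-Tolerant Flow with a fixed flow value they gave a 2-approximation.

Feldmann, Mukherjee and van Leeuwen [10] proved W[1]-hardness already for one root and demands equal to 2.

To our knowledge, no polynomial algorithm was known even for $u\equiv1$ and the two demands $(s,t_1,1)$ and $(s,t_2,2)$. This case is called *1-2-connected Directed 2 Steiner Tree* in [1], which describes its complexity as a long-standing open question.

### New results

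**Theorem 1.** DSND can be solved deterministically in time $|I|^{O(D^4)}$.

**Corollary 2.** The following problems are solvable in polynomial time.

1. Survivable network design with fixed total demand, in directed or undirected graphs, with edge-disjoint or internally vertex-disjoint paths. This includes $k$-connected Directed Steiner Tree with $k$ and the number of terminals fixed.
2. The problem 2-SCSS-$(k_1,k_2)$ of [5], for all fixed $k_1,k_2$.
3. Fault-Tolerant Path, for every fixed number of failures.
4. Fault-Tolerant Flow, for every fixed flow value.

The last three problems are defined in Section 7. By [6], the exponent in Theorem 1 must grow at least linearly with $D$ under ETH. We do not determine its optimal order.

### Approach

We start from the idea of Eiben et al. [7], which builds on [9]: find small separators in the *optimal solution*, and use them for dynamic programming. Their separators come from rerouting. Along a demand path only certain first and last contacts matter, and long stretches between them can be replaced. We replace the middle of each demand path by $D$ disjoint bypasses, a version of rerouting that survives arc failures.

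Small separators alone do not suffice here. Two partial solutions computed independently may use the same arc. This is harmless for reachability, but it can violate a capacity. We therefore extend the separators of the unknown optimum to vertex sets of the *host graph*, drawn from a family that can be enumerated in advance.

Section 3 turns rerouting into real-valued separators. Section 4 uses them to cover the optimum recursively by "windows" of decreasing scale. Section 5 rounds each window to a set with a short description, and Section 6 gives the dynamic program. We also use two standard ideas: averaging over level sets, as in [12], and keeping a boundary small by repeatedly halving it, as for directed tree decompositions [11].

## 2. Preliminaries

### The optimum

Delete loops and check that $A$ is feasible. Scale the costs to integers, number the arcs $e_1,\dots,e_m$, and replace $c(e_j)$ by $2^{m+1}c(e_j)+2^j$. An optimum for the new costs is an optimum for the old ones. So we may assume that **costs are positive integers and distinct arc sets have distinct costs**.

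Let $H\subseteq A$ be the unique optimum. For each demand $i$, fix $d_i$ simple $s_i$–$t_i$ paths in $H$ that together use each arc $e$ at most $u(e)$ times. Call all these paths $P_1,\dots,P_D$. Their union is feasible, so it equals $H$. Let $T$ be the set of their vertices.

For $Z\subseteq V$, let $A[Z]$ be the set of arcs with both ends in $Z$, and put $H[Z]=H\cap A[Z]$. A *segment* of $Z$ is a maximal subpath of some $P_j$ with all its vertices in $Z$. It may be a single vertex. Let $\operatorname{seg}(Z)$ be the number of segments, counted separately for each $j$. Thus $\operatorname{seg}(V)=D$, and $\operatorname{seg}(Z)$ depends only on $Z\cap T$.

If at most $k$ arcs of $H[Z]$ leave a set $S$, then
$$\operatorname{seg}(Z\cap S)\le \operatorname{seg}(Z)+Dk. \tag{1}$$
Indeed, each segment of $Z\cap S$ ends at the end of a segment of $Z$ or just before its path uses one of these $k$ arcs. By symmetry, (1) also holds if at most $k$ arcs of $H[Z]$ enter $S$.

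### Energy

Write $z_+=\max(z,0)$. For costs $\gamma:A\to\mathbb R_{\ge0}$ and a function $\varphi:V\to\mathbb R$, define
$$\operatorname{ex}_\gamma(\varphi,xy)=\bigl(\varphi(x)-\varphi(y)-\gamma(xy)\bigr)_+,\qquad E_\gamma(\varphi)=\sum_{e\in A}\operatorname{ex}_\gamma(\varphi,e).$$
We call these the *excess* and the *energy*. Without a subscript, they refer to the costs that are **zero on $H$ and equal to $c$ elsewhere**. In particular, $E(\varphi)$ bounds the sum of all drops of $\varphi$ along arcs of $H$.

We use three immediate facts.

- **(E1)** On each arc, the excess of a pointwise maximum or minimum of functions is at most the sum of their excesses.
- **(E2)** If $g$ is nondecreasing and 1-Lipschitz, then $\operatorname{ex}_\gamma(g\circ\varphi,e)\le\operatorname{ex}_\gamma(\varphi,e)$.
- **(E3)** If $\gamma=c$ outside $H$, then $E(\varphi)\le E_\gamma(\varphi)+\gamma(H)$.

For (E1), compare with the function that attains the maximum at the tail, or the minimum at the head.

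### A minimum-cost flow lemma

The *imbalance* of a flow at a vertex is its outflow minus its inflow. We regard an arc set $f$ as a 0/1 flow. Its *residual graph* for costs $\gamma$ has an arc $x\to y$ of length $\gamma(xy)$ for each $xy\notin f$, and an arc $y\to x$ of length $-\gamma(xy)$ for each $xy\in f$. The capacities $u$ play no role in this definition.

**Lemma 3.** Let $\gamma\ge0$, let $Y,B\subseteq V$ be disjoint, and let $L>0$. There is an arc set $f$ with the following properties.

(a) It is a union of arc-disjoint paths from $Y$ to $B$, each of $\gamma$-cost at most $L$. No arc of $f$ has its head in $Y$.

(b) It is a cheapest arc set with its imbalance vector, so its residual graph has no negative cycle.

(c) For any $N\subseteq Y$, let $\delta:V\to\mathbb R\cup\{\infty\}$ be the residual distance from $N$. Then $\delta\ge0$ on $Y$ and $\delta\ge L$ on $B$. Moreover,
$$\delta(y)\le\delta(x)+\gamma(xy)\quad(xy\notin f),\qquad \delta(x)\le\delta(y)\quad(xy\in f).$$

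*Proof.* Consider the arc sets with zero imbalance outside $Y\cup B$. The *value* of such a set is its total imbalance on $Y$. Choose $f$ to maximize $L\cdot\operatorname{value}(f)-\gamma(f)$ and, subject to that, to have fewest arcs.

Decompose $f$ into cycles and paths, where each path has both ends in $Y\cup B$ and no internal vertex there. Any piece other than a $Y$–$B$ path of cost at most $L$ could be deleted without decreasing the objective. This proves (a).

Arc sets with the same imbalance have the same value. Toggling the arcs of a residual cycle preserves the imbalance and changes the cost by the length of the cycle. This proves (b).

Toggling a residual $Y$–$Y$ path of negative length, or a residual $Y$–$B$ path of length less than $L$, would increase the objective. This gives the two lower bounds in (c). The other inequalities follow from the triangle inequality. ∎

## 3. Separators from rerouting

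In this section fix $r>0$ and weights $\mu:V\to\mathbb R_{\ge0}$. An *upper separator* is a function $\varphi:V\to[0,3r]$ such that
$$\mu(\{v:\varphi(v)\ne0\})\le\mu(V)/2.$$
A *lower separator* is a function $\varphi:V\to[-3r,0]$ satisfying the same inequality. A separator *isolates* a vertex set $R$ if $|\varphi|=3r$ on $R$.

**Lemma 4.** There are upper separators $\varphi_1^+,\dots,\varphi_D^+$ and lower separators $\varphi_1^-,\dots,\varphi_D^-$ with the following properties, where $\Phi^+=\max_j\varphi_j^+$ and $\Phi^-=\min_j\varphi_j^-$.

(a) Each of $\varphi_j^+$, $\varphi_j^-$, $\Phi^+$ and $\Phi^-$ has energy $E$ at most $18D^2r$.

(b) The set $M=\{v:\Phi^+(v)<3r,\ \Phi^-(v)>-3r\}$ satisfies $c(H[M])\le6D^2r$.

The plan is to keep the prefixes and suffixes of the paths $P_j$ that are easy to isolate, and to bypass the rest. Bypasses should be able to use kept arcs for free. But making arcs free changes which prefixes are easy to isolate. A fixed point resolves this circularity. It is needed only in the analysis.

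*Proof.* Put $\Gamma=6Dr$.

**Step 1: discounted costs.** Let $\Omega$ be the compact convex set of cost functions $\gamma$ with $0\le\gamma\le c$ on $H$ and $\gamma=c$ outside $H$. For $\gamma\in\Omega$ and $R\subseteq V$, put
$$\sigma_\gamma^+(R)=\min\bigl(2\Gamma,\ \inf\{E_\gamma(\varphi):\varphi\text{ is an upper separator isolating }R\}\bigr),$$
where $\inf\emptyset=\infty$. Define $\sigma^-_\gamma$ in the same way with lower separators. Both are continuous in $\gamma$, because $|E_\gamma(\varphi)-E_{\gamma'}(\varphi)|\le\|\gamma-\gamma'\|_1$ for all $\varphi$. Both vanish for $R=\emptyset$.

Let $P_j^{\le x}$ be the vertex set of the prefix of $P_j$ ending at $x$, and $P_j^{\ge y}$ that of the suffix starting at $y$. For $e=xy\in H$, put
$$\tau_e(\gamma)=\min_{j:\,e\in P_j}\ \min\bigl(\sigma_\gamma^+(P_j^{\le x}),\ \sigma_\gamma^-(P_j^{\ge y})\bigr)\in[0,2\Gamma].$$
Replacing $\gamma(e)$ by $c(e)\,(\tau_e(\gamma)-\Gamma)_+/\Gamma$ for every $e\in H$ defines a continuous map $\Omega\to\Omega$. By Brouwer's theorem it has a fixed point $\gamma$. Fix this $\gamma$ and omit it from $\sigma^\pm$ and $\tau_e$. Then
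$$\tau_e\le\Gamma\ \Rightarrow\ \gamma(e)=0,\qquad \tau_e=2\Gamma\ \Rightarrow\ \gamma(e)=c(e). \tag{2}$$
Let $K=\{e\in H:\tau_e\le\Gamma\}$, so that $\gamma(K)=0$.

**Step 2: bypasses.** Suppose that $P_j$ has an arc outside $K$. Let $x$ be the tail of its first such arc and $y$ the head of its last such arc. The sets $R=P_j^{\le x}$ and $R'=P_j^{\ge y}$ are disjoint, and all arcs of this prefix and this suffix lie in $K$. By the definition of $K$,
$$\sigma^+(R)>\Gamma\quad\text{and}\quad\sigma^-(R')>\Gamma. \tag{3}$$

Apply Lemma 3 with costs $\gamma$, $Y=N=R$, $B=R'$ and $L=6r$. We claim that $f$ consists of at least $D$ paths.

Suppose not, and put $\varphi=3r-\min(\max(\delta,0),6r)$. Then $\varphi=3r$ on $R$ and $\varphi=-3r$ on $R'$. Arcs outside $f$ have zero $\gamma$-excess. Along each path of $f$, the function $\varphi$ is nonincreasing and drops by $6r$ in total. Hence $E_\gamma(\varphi)\le\Gamma$.

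One of the disjoint sets $\{\varphi>0\}$ and $\{\varphi<0\}$ has weight at most $\mu(V)/2$. In the first case, $\max(\varphi,0)$ is an upper separator isolating $R$. In the second, $\min(\varphi,0)$ is a lower separator isolating $R'$. By (E2), either case contradicts (3).

So we can choose $D$ arc-disjoint paths from $R$ to $R'$, each of $\gamma$-cost at most $6r$. Call them the *bypasses* of $P_j$.

**Step 3: comparison with the optimum.** Let $F$ be the union of $K$ and all bypasses. Then $\gamma(F)\le D\Gamma$.

We claim that $F$ is feasible. Otherwise, by the max-flow min-cut theorem, there are a demand $i$ and a set $C\subseteq F$ with $u(C)<d_i$ such that $F\setminus C$ has no $s_i$–$t_i$ path. The $d_i$ paths chosen for demand $i$ respect the capacities, so one of them, say $P_j$, avoids $C$.

If $P_j\subseteq K$, this is already a contradiction. If not, $P_j$ has $D$ arc-disjoint bypasses. Since $|C|\le u(C)<D$, one of them avoids $C$. Follow $P_j$ to the start of this bypass, take the bypass, and follow $P_j$ from its end. The two parts of $P_j$ lie in $K$, so this is an $s_i$–$t_i$ walk in $F\setminus C$, again a contradiction.

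The function $c-\gamma$ is nonnegative and vanishes outside $H$. Therefore
$$c(H)\le c(F)=\gamma(F)+(c-\gamma)(F)\le D\Gamma+c(H)-\gamma(H),$$
which gives
$$\gamma(H)\le D\Gamma. \tag{4}$$

**Step 4: the separators.** Let $R_j$ be the longest prefix of $P_j$, possibly empty, with $\sigma^+(R_j)<2\Gamma$. Choose an upper separator $\varphi_j^+$ isolating $R_j$ with $E_\gamma(\varphi_j^+)<2\Gamma$. Likewise, let $R'_j$ be the longest suffix with $\sigma^-(R'_j)<2\Gamma$, and choose a lower separator $\varphi_j^-$ isolating it with $E_\gamma(\varphi_j^-)<2\Gamma$.

By (E1), each function in (a) has $E_\gamma\le2D\Gamma$. By (E3) and (4), it has $E\le3D\Gamma=18D^2r$.

The set $M$ avoids every $R_j$ and every $R'_j$. So if $e=xy\in H[M]$ lies on $P_j$, then $\sigma^+(P_j^{\le x})=\sigma^-(P_j^{\ge y})=2\Gamma$. Hence $\tau_e=2\Gamma$, and $\gamma(e)=c(e)$ by (2). By (4), $c(H[M])\le\gamma(H)\le6D^2r$. ∎

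## 4. Windows

Fix the constants
$$w=108D^2,\qquad W=113wD=O(D^3).$$

A *window of scale $r>0$* is a pair of functions $p,q:V\to[0,r]$. For $0\le a<r$, put
$$U_a=\{v:p(v)\ge r-a,\ q(v)\le a\}.$$
The *core* of the window is $U_0$, its *halo* is $U_{r/4}$, and its *support* is $\{v:p(v)>0,\ q(v)<r\}$. The sets $U_a$ increase with $a$, and all of them lie in the support.

The *load* of an arc $e$ is $\operatorname{ex}(p,e)+\operatorname{ex}(q,e)$, plus $c(e)$ if $e$ is an arc of $H$ with both ends in the support. The window is *light* if its total load is at most $wr$, that is,
$$E(p)+E(q)+c(H[\text{support}])\le wr.$$

**Lemma 5.** The halo of a light window of scale $4r/3$ is covered by the cores of $2D+1$ light windows of scale $r$.

*Proof.* Let $(\bar p,\bar q)$ be the given window, and put
$$p=\min(\bar p,r),\qquad q=(\bar q-r/3)_+.$$
Then $(p,q)$ is a window of scale $r$. Its core is the halo of $(\bar p,\bar q)$, and the two windows have the same support. By (E2), its total load is at most $4wr/3$.

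Let $\mu(x)$ be the total load, in $(p,q)$, of the arcs with tail $x$. Apply Lemma 4 to $\mu$ and $r$. Write $\langle z\rangle=\min(\max(z,0),r)$. We construct three kinds of windows.

**One window for each upper separator** $\varphi=\varphi_j^+$. Put
$$p'=\min(p,\langle\varphi-r\rangle),\qquad q'=\min(q,\langle\varphi\rangle).$$
Its core contains every vertex of the core of $(p,q)$ with $\varphi\ge2r$. At a vertex with $p'>0$ we have $p>0$ and $\varphi>r$, and hence $q'=q$. So its support lies both in the support of $(p,q)$ and in $\{\varphi\neq0\}$.

By (E1) and (E2), the load of each arc $e$ increases by at most $2\operatorname{ex}(\varphi,e)$. If the tail $x$ of $e$ has $\varphi(x)=0$, then $p'(x)=q'(x)=0$ and the new load of $e$ is zero.

**One window for each lower separator** $\varphi=\varphi_j^-$. Put
$$p'=\max(p,\langle\varphi+r\rangle),\qquad q'=\max(q,\langle\varphi+2r\rangle).$$
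Its core contains every vertex of the core of $(p,q)$ with $\varphi\le-2r$. At a vertex with $q'<r$ we have $q<r$ and $\varphi<-r$, and hence $p'=p$. So again its support lies both in the support of $(p,q)$ and in $\{\varphi\ne0\}$, and the load of each arc $e$ increases by at most $2\operatorname{ex}(\varphi,e)$.

Suppose that $e=xy$ and $\varphi(x)=0$. Then $p'(x)=r=\langle\varphi(x)+r\rangle$ and $p'(y)\ge\langle\varphi(y)+r\rangle$. By (E2), $\operatorname{ex}(p',e)\le\operatorname{ex}(\varphi,e)$, and the same argument applies to $q'$. Since $x$ is outside the new support, the new load of $e$ is at most $2\operatorname{ex}(\varphi,e)$.

For both kinds of window, the total load is therefore at most
$$\mu(\{\varphi\ne0\})+2E(\varphi)\le\tfrac23wr+36D^2r=wr.$$

**One window for the remaining vertices.** Put
$$p^*=\langle\Phi^-+3r\rangle,\qquad q^*=\langle\Phi^+-2r\rangle.$$
Its core is $\{\Phi^-\ge-2r,\ \Phi^+\le2r\}$, which contains every vertex of the core of $(p,q)$ not yet covered. Its support is the set $M$ of Lemma 4. By (E2) and that lemma, its total load is at most $(18+18+6)D^2r\le wr$. ∎

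## 5. Describing a window by few vertices

Windows depend on the unknown optimum. We now replace them by sets that depend only on the input and on $O(W)$ vertices.

A *flow ball* is a set obtained as follows, either in $G$ or in $G$ with all arcs reversed.

1. Choose $b\in\mathbb Z^V$ with $\|b\|_1\le2W$ that is the imbalance of some arc set. Let $f$ be the unique cheapest arc set with imbalance $b$, for the costs $c$.
2. Choose $N\subseteq V$ with $|N|\le W$. Let $\delta$ be the distance from $N$ in the residual graph of $f$.
3. Choose $\theta\in\mathbb R$ and take the set $\{v:\delta(v)\le\theta\}$.

A *region* is an intersection of two flow balls. There are $n^{O(W)}$ choices of $(b,N)$, and each gives at most $n+1$ distinct sets. So all regions can be listed in time $|I|^{O(W)}$ by minimum-cost flow and shortest-path computations.

A region $Z$ *represents* a window if
$$T\cap\text{core}\ \subseteq\ T\cap Z\ \subseteq\ \text{halo}\qquad\text{and}\qquad\operatorname{seg}(Z)\le W.$$

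**Lemma 6.** Every light window is represented by a region.

*Proof.* Let $(p,q)$ be light of scale $r$, and put $\eta=r/16$. The halo is $U_{4\eta}$.

**Two level sets with few segments.** Let $k(a)$ be the number of arcs of $H$ leaving $\{p\ge r-a\}$ plus the number entering $\{q\le a\}$. Then
$$\int_0^r k(a)\,da\le\sum_{xy\in H}\Bigl((p(x)-p(y))_++(q(x)-q(y))_+\Bigr)\le wr.$$
So there are $a\in[0,\eta]$ and $a'\in[3\eta,4\eta]$ with $k(a),k(a')\le16w$. Put $Y=T\cap U_a$ and $Y'=T\cap U_{a'}$. Applying (1) twice, and using that the window is light, we get
$$\operatorname{seg}(Y),\operatorname{seg}(Y')\le D(1+16w),\qquad c(H[Y])\le c(H[Y'])\le wr. \tag{5}$$

**A flow ball around $Y$.** Let $B=\{v:p(v)<r-3\eta\}$, which is disjoint from $Y$. Apply Lemma 3 with costs $c$, the sets $Y$ and $B$, and $L=\eta$.

Along each path of $f$, the function $p$ drops by more than $2\eta$, while the path costs at most $\eta$. So each path contributes at least $\eta$ to $E(p)$. It follows that $f$ has at most $16w$ paths, and its imbalance has norm at most $2W$.

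Form $N\subseteq Y$ as follows. On each segment of $Y$, select the first vertex. Then repeatedly select the first vertex whose distance along the segment from the previous selection exceeds $\eta/2$. The segments have total cost at most $Dwr$, so
$$|N|\le D(1+16w)+32wD\le W.$$

Let $\delta$ be the residual distance from $N$. No arc of a segment of $Y$ lies in $f$, because its head is in $Y$. Hence $\delta\le\eta/2$ on $Y$. Lemma 3 gives $\delta\ge\eta$ on $B$. So for every $\theta\in[\eta/2,\eta)$, the flow ball $\{\delta\le\theta\}$ contains $Y$ and avoids $B$.

Since $\delta$ is nondecreasing along each path of $f$, at most $16w$ arcs of $f$ leave this ball. An arc $e\notin f$ leaves it only for $\theta$ in an interval of length at most $c(e)$. By (5) and averaging, for some $\theta\in[\eta/2,\eta)$ at most $wr/(\eta/2)=32w$ arcs of $H[Y']\setminus f$ leave the ball.

We obtain a flow ball $S^+\supseteq Y$ such that $p\ge r-3\eta$ on $S^+$ and at most $48w$ arcs of $H[Y']$ leave $S^+$.

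**The region.** Repeat the last construction in the reversed graph, with $r-q$ in place of $p$. The energy of $r-q$ in the reversed graph is $E(q)$. This gives a flow ball $S^-\supseteq Y$ such that $q\le3\eta$ on $S^-$ and at most $48w$ arcs of $H[Y']$ enter $S^-$.

Let $Z=S^+\cap S^-$. Then $T\cap U_0\subseteq Y\subseteq T\cap Z\subseteq Y'\subseteq U_{4\eta}$. Finally, (1) and (5) give
$$\operatorname{seg}(Z)=\operatorname{seg}(Y'\cap S^+\cap S^-)\le D(1+16w)+96wD\le W.\qquad∎$$

## 6. The algorithm

A *state* is a tuple $(Z,b_1,\dots,b_h)$, where $Z$ is a region, $b_i\in\mathbb Z^V$, and $\sum_i\|b_i\|_1\le2W$. There are $|I|^{O(W)}$ states. A set $F\subseteq A[Z]$ *realizes* the state if, for each $i$ separately, $F$ carries a flow with imbalance $b_i$ that respects the capacities $u$. This can be tested with $h$ maximum-flow computations.

Let $g_i$ be the sum of the unit flows along the $d_i$ paths chosen for demand $i$. For a region $Z$ with $\operatorname{seg}(Z)\le W$, let $b_i$ be the imbalance of the restriction of $g_i$ to $A[Z]$. Each segment of $Z$ contributes at most 2 to $\sum_i\|b_i\|_1$. So $(Z,b_1,\dots,b_h)$ is a state, which we call the *true state* of $Z$.

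**Lemma 7.** The unique cheapest realization of the true state of $Z$ is $H[Z]$.

*Proof.* The set $H[Z]$ realizes the state by definition. Let $F$ be any realization. For each $i$, add its flow with imbalance $b_i$ to the restriction of $g_i$ to $A\setminus A[Z]$. These two flows use disjoint sets of arcs, so their sum respects the capacities. The sum has the same imbalance as $g_i$.

Hence $(H\setminus A[Z])\cup F$ is feasible, and optimality of $H$ gives $c(F)\ge c(H[Z])$. Distinct arc sets have distinct costs, so the minimizer is unique. ∎

The algorithm keeps a table with at most one realization for each state. Put $r_\nu=(4/3)^\nu/(2w)$, and let $\nu^*$ be the least nonnegative integer with $wr_{\nu^*}\ge c(A)$. This number is polynomial in $|I|$.

> **Round 0.** Store $\emptyset$ for every state in which all $b_i$ are zero.
>
> **Round $\nu=1,\dots,\nu^*$.** Go through all choices of
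> - a state, with region $Z$;
> - sets $F_1,\dots,F_{2D+1}$, not necessarily distinct, stored at the end of the previous round;
> - a set $J$ of at most $(2D+1)W$ arcs.
>
> Form $F=(F_1\cup\dots\cup F_{2D+1}\cup J)\cap A[Z]$. Store $F$ for the state if it realizes the state and the state has no entry or a more expensive one.
>
> **Output** the cheapest stored set that is feasible for the instance.

The running time is $|I|^{O(DW)}=|I|^{O(D^4)}$.

**Lemma 8.** Let $0\le\nu\le\nu^*$, and let $Z$ represent a light window of scale $r_\nu$. From the end of round $\nu$ on, the true state of $Z$ stores $H[Z]$.

*Proof.* By Lemma 7, it suffices to show that $H[Z]$ is offered to this state by round $\nu$. We use induction on $\nu$.

For $\nu=0$, the total load is at most $1/2$. Costs are positive integers, so no arc of $H$ has both ends in the support. Since $T\cap Z$ lies in the support, $H[Z]=\emptyset$ and all $b_i$ are zero. Round 0 stores this set.

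Let $\nu\ge1$. By Lemma 5, the halo of the window is covered by the cores of $2D+1$ light windows of scale $r_{\nu-1}$. By Lemma 6, these windows are represented by regions $Z_1,\dots,Z_{2D+1}$. Thus
$$T\cap Z\subseteq Z_1\cup\dots\cup Z_{2D+1}.$$
By induction, each set $F_l=H[Z_l]$ is stored at the end of round $\nu-1$.

Let $J$ consist of the arcs of $H$ that leave some $Z_l$. Each arc of $H$ leaving $Z_l$ directly follows a segment of $Z_l$ on one of the paths, so $|J|\le(2D+1)W$.

An arc of $H[Z]$ has its tail in some $Z_l$, and therefore lies in $F_l$ or in $J$. Conversely, $J$ and all the $F_l$ are subsets of $H$. So this choice in round $\nu$ produces exactly $F=H[Z]$. ∎

*Proof of Theorem 1.* Consider the window of scale $r_{\nu^*}$ with $p\equiv r_{\nu^*}$ and $q\equiv0$. Its core is $V$, and its total load is $c(H)\le wr_{\nu^*}$, so it is light. By Lemma 6 it is represented by a region $Z\supseteq T$. By Lemma 8, the set $H[Z]=H$ is stored at the end. Since $H$ is the cheapest feasible set, the algorithm outputs it. ∎

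## 7. Proof of Corollary 2

**1. Disjoint paths.** The directed arc-disjoint problem is DSND with $u\equiv1$.

For internally vertex-disjoint paths, split each vertex $v$ into an arc $v^-v^+$ of cost 0 and capacity 1. Replace each arc $xy$ by $x^+y^-$, and each terminal pair $(s,t)$ by $(s^+,t^-)$.

For an undirected graph, first replace each edge $xy$ by two new vertices $a,b$, the zero-cost arcs $xa,ya,bx,by$, and an arc $ab$ with the cost of the edge. Give all five arcs capacity 1. Buying $ab$ then lets each demand use the edge once, in either direction. These reductions preserve $D$.

**2. 2-SCSS-$(k_1,k_2)$.** Here we seek $k_1$ paths from $s$ to $t$ and $k_2$ paths from $t$ to $s$. Each arc is paid for as many times as the larger of its numbers of uses in the two families. Replace each arc by $\max(k_1,k_2)$ parallel copies of capacity 1. This is DSND with $D=k_1+k_2$.

**3. Fault-Tolerant Path.** Each arc is *safe* or *vulnerable*. We seek a cheapest arc set that contains an $s$–$t$ path after any set of at most $k$ vulnerable arcs fails. Equivalently, every $s$–$t$ cut of the solution must contain a safe arc or at least $k+1$ arcs. Give vulnerable arcs capacity 1 and safe arcs capacity $k+1$, and use the single demand $(s,t,k+1)$.

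**4. Fault-Tolerant Flow.** We seek a cheapest arc set that contains $\ell$ arc-disjoint $s$–$t$ paths after at most one vulnerable arc fails. By Menger's theorem, this means that every $s$–$t$ cut of the solution contains at least $\ell$ safe arcs or at least $\ell+1$ arcs.

We use a choice of capacities known from flexible graph connectivity [2, 3]. Give vulnerable arcs capacity $\ell$ and safe arcs capacity $\ell+1$. A cut satisfies the condition exactly when its capacity is at least $\ell(\ell+1)$. So this is DSND with the single demand $(s,t,\ell(\ell+1))$. ∎
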